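\documentclass{amsart}
\usepackage{amsmath,amssymb,array}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\Lg}{\mathfrak g}
\newcommand{\Lk}{\mathfrak k}
\newcommand{\Ln}{\mathfrak n}
\newcommand{\Lq}{\mathfrak q}
\newcommand{\Lt}{\mathfrak t}
\newcommand{\sff}{\mathrm{II}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\title{Optimal bounds for focal radii of orbits and diameters of orbit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every isometric action of a compact Lie group $K$ on a unit sphere $S^n$ has an explicit orbit with principal curvatures at most $\sqrt3$, and this constant is optimal. For nontransitive actions and $n\ge2$ we also find the least possible diameter of $S^n/K$. It is $\pi/6$ for connected groups and $\frac12\arccos\bigl(\tan(3\pi/10)/\sqrt3\bigr)$ in general.
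\end{abstract}

\maketitle

Consider a compact group $K$ of isometries of the unit sphere $S^n$. We answer two questions about its orbits:
\begin{quote}
\emph{How flat an orbit can one always find? What is the least positive value of $\diam(S^n/K)$ for $n\geq2$?}
\end{quote}
Gorodski and Saturnino~\cite{GS} found an orbit, built from a highest weight vector, with principal curvatures at most $4\sqrt{14}$. Their result is an ingredient in the theorem of Gorodski, Lange, Lytchak and Mendes~\cite{GLLM} that positive diameters are bounded below by a universal constant. That constant is not computed in general, and for connected groups the proof gives about $1/30$. Dunbar, Greenwald, McGowan and Searle~\cite{DGMS} found the optimal bound for $n\le3$ and for actions of cohomogeneity one. For finite groups, Green~\cite{Gr} showed that the diameter tends to $\pi/2$ as $n\to\infty$.

Write $r(M)$ for the normal injectivity radius, or reach, of a compact submanifold $M\subset S^n$, with $r(S^n)=\infty$. It is a lower bound for the focal radius of $M$.

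\begin{thm}\label{A}
Let a compact connected Lie group $K$ act on $S^n$ through a nontrivial irreducible representation $\rho$.
\begin{enumerate}
\item[(a)] If $\rho$ has an invariant complex structure and $v$ is a unit highest weight vector, then $r(Kv)\ge\arccot\sqrt2$.
\item[(b)] If it has none and $v$ is a unit highest weight vector of the complexification, then the orbit through $p=\sqrt2\re v$ satisfies $r(Kp)\ge\arccot\sqrt3=\pi/6$.
\end{enumerate}
Consequently, every isometric action of a compact Lie group on $S^n$ has an orbit whose principal curvatures lie in $[-\sqrt3,\sqrt3]$.
\end{thm}

\begin{thm}\label{B}
Let $n\ge2$ and let $K\subset O(n+1)$ be closed and not transitive on $S^n$.
\begin{enumerate}
\item[(a)] If $K$ is connected, or if $\dim K\ge4$, then $\diam(S^n/K)\ge\pi/6$.
\item[(b)] In all cases,
\[ \diam(S^n/K)\ \ge\ \delta_0:=\frac12\arccos\frac{\tan(3\pi/10)}{\sqrt3}=0.326\ldots, \]
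and the inequality is strict if $n\ne3$.
\end{enumerate}
\end{thm}

None of these constants can be improved. For the adjoint action of $G_2$ on $S^{13}$, the orbit space is an interval of length $\pi/6$ and every orbit has focal radius at most $\pi/6$. The value $\delta_0$ is attained on $S^3$ by the product of the Hopf circle and the binary icosahedral group~\cite{DGMS}. The highest weight orbit of $SU(2)$ in $S^m\C^2$ has largest principal curvature $\sqrt{2-2/m}$.

The curvature bound behind Theorem~\ref{A}(a) is not new. By the Gauss equation it amounts to the positivity of the holomorphic sectional curvature of flag manifolds, recently proved by Li and Petersen~\cite{LP} (see also~\cite{Le}). They damp a tangent vector exponentially along a grading. So does our Proposition~\ref{curv}, which we prove because we need an exact formula. The main work is in the real case, where the constant $\sqrt3$ arises. The reach of Veronese and Segre--Veronese manifolds was computed in~\cite{CLR,BE} by treating curvature and double normals separately, as we do.

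For disconnected groups we follow the plan of~\cite{GLLM}, namely an analysis of normal subgroups followed by a volume count. Only Theorem~\ref{B}(b) depends on the classification of finite simple groups, which enters through the tables and degree bounds of~\cite{HM,LS}.

\section{Preliminaries}

\subsection{Geometric remarks}\label{geom}
The number $r(M)$ is the minimum of the focal radius of $M$ and half the length of a shortest geodesic segment orthogonal to $M$ at both ends. Hence an orbit $M=Kp$ satisfies $r(M)\ge r$, where $r\le\pi/4$, provided that
\begin{enumerate}
\item[(i)] $|\sff(U,U)|\le|U|^2\cot r$ for all $U\in T_pM$, and
\item[(ii)] $\ip pq\le\cos2r$ for every $q\in M\setminus\{p\}$ orthogonal to $T_pM$.
\end{enumerate}
If $M\ne S^n$, some point is at distance $r(M)$ from $M$. Thus $\diam(S^n/G)\ge r(M)$ for every group $G$ preserving $M$.

Invariant polynomials give a second lower bound; compare~\cite{CDZ}.

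\begin{lem}\label{bern}
If a $K$-invariant polynomial $\Phi$ of degree at most $d$ is nonconstant on $S^n$, then $\diam(S^n/K)\ge\pi/d$.
\end{lem}

\begin{proof}
Normalize so that $\Phi(S^n)=[-1,1]$. Along a great circle, the Bernstein--Szeg\H o inequality gives $\Phi'^2+d^2\Phi^2\le d^2$. So the invariant function $\arccos\Phi$ is $d$-Lipschitz, and its range is $[0,\pi]$.
\end{proof}

\subsection{Algebraic remarks}
Let $K$ be connected, with Lie algebra $\Lk$, maximal abelian subalgebra $\Lt$ and $\Lg=\Lk\otimes\C$. Fix an invariant bilinear form $(\cdot,\cdot)$ on $\Lg$ that is positive definite on $i\Lk$, and use it to view weights as elements of $i\Lt$. Let $x\mapsto x^*$ be the conjugation of $\Lg$ over $i\Lk$, and put $|x|^2=(x,x^*)$.

Let $V$ be a nontrivial irreducible unitary $K$-module, with Hermitian product linear in the first variable. Let $v$ be a unit vector of highest weight $\lambda$. We write $H$ for $\lambda$ regarded as an element of $\Lg$. The operator $D=|\lambda|^2-H$ on $V$ is nonnegative, with kernel $\C v$.

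Put $d_\alpha=(\lambda,\alpha)$ for each root $\alpha$, and $\Ln_\pm=\sum_{d_\alpha>0}\Lg_{\pm\alpha}$. The stabilizer $\Lq\subset\Lg$ of $\C v$ is complementary to $\Ln_-$. Set $T=\Ln_-v$, and denote by $y^T$ the orthogonal projection of $y$ to $T$. For $F\in\Lg_{-\alpha}\subset\Ln_-$ we have
\[ |Fv|^2=d_\alpha|F|^2,\qquad DFv=d_\alpha Fv. \]

Define $m(y,y')\in\Lg$ by $(m(y,y'),x)=\ip{xy}{y'}$ for all $x\in\Lg$, and put $m(y)=m(y,y)$. Then $m(y',y)=m(y,y')^*$. Pairing with $\Lt$ and with root vectors gives
\begin{equation}\label{mv}
m(y,v)=\ip yvH+F,\qquad\text{where }F\in\Ln_-\text{ and }Fv=Dy^T .
\end{equation}
Take adjoints and translate by $g\in K$. For $z=gv$ we obtain
\begin{equation}\label{mz}
m(z,y)\in\ip zy\,m(z)+\Ln_z,\qquad \Ln_z:=\Ad_g\Ln_+ .
\end{equation}
Here $m(z)=\Ad_gH$, so $|m(z)|=|\lambda|$ and $m(z)z=|\lambda|^2z$. The elements of $\Ln_z$ are nilpotent, annihilate $z$ and are orthogonal to $m(z)$.

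\section{The case of complex representations}\label{complex}

The tangent space of $Kv$ at $v$ is $i\R v\oplus T$. The second fundamental form of $Kv$ in the unit sphere vanishes on $i\R v$. On $T$ it is complex bilinear, and for $f\in\Ln_-$ the vector $\sff(fv,fv)$ is the component of $f^2v$ orthogonal to $\C v+T$ \cite[Lemma~3]{GS}.

\begin{prop}\label{curv}
For $u\in T$ put $\mu(u)=|u|^2H-m(u)$ and $u_t=e^{-tD}u$. Then
\[ |\sff(u,u)|^2=2|u|^4-R(u),\qquad\text{where } R(u)=4\int_0^\infty|\mu(u_t)|^2\,dt . \]
\end{prop}

\begin{proof}
Let $(x_j)$ be an orthonormal basis of $i\Lk$. The operator $A=|\lambda|^2-\sum x_j\otimes x_j$ on $V\otimes V$ is self-adjoint, commutes with $\Lg$ and annihilates $v\otimes v$. So it annihilates $z\otimes z$ for every $z$ in the orbit of $v$ under the complexified group. These are Kostant's quadratic equations.

Write $u=fv$ with $f\in\Ln_-$, and $w=\sff(u,u)$. For a suitable $f'\in\Ln_-$,
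\[ \exp(tf+t^2f')v=v+tu+\tfrac12t^2w+O(t^3). \]
The coefficient of $t^2$ in Kostant's equations gives $A(u\otimes u+y)=0$, where $y=\frac12(v\otimes w+w\otimes v)$. Hence $\ip{A(u\otimes u)}{u\otimes u}=\ip{Ay}y$. Since $(\mu(u),H)=\ip{Du}u$, the left side is
\[ |\lambda|^2|u|^4-|m(u)|^2=2|u|^2\ip{Du}u-|\mu(u)|^2 . \]
Since $w\perp\Lg v$, the right side is $\frac12\ip{Dw}w$.

Apply this identity to $u_t$, noting that $\sff(u_t,u_t)=e^{-tD}w$. It becomes
\[ \frac d{dt}\bigl(|e^{-tD}w|^2-2|u_t|^4\bigr)=4|\mu(u_t)|^2 . \]
Integration over $[0,\infty)$ gives the result.
\end{proof}

Thus condition (i) of Subsection~\ref{geom} holds with $\cot r=\sqrt2$. For (ii), let $q\in Kv$ be orthogonal to $T_v(Kv)$. Then $a=\ip qv$ is real and $q^T=0$, so $m(q,v)=aH$ by~\eqref{mv}. Now~\eqref{mz} gives $aHq=a|\lambda|^2q$. Hence $a=0$ or $q=\pm v$, and Theorem~\ref{A}(a) follows.

\section{The case of non-complex representations}\label{real}

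Now $V$ is the complexification of $\R^{n+1}$, with conjugation $\sigma$, and we may take $K$ to be semisimple. The form $B(y,y')=\ip y{\sigma y'}$ is bilinear, symmetric and invariant. Put $j(y)=(y+\sigma y)/\sqrt2$, so that $p=j(v)$ and $M=Kp=j(Kv)$.

Suppose that a simple factor is $G_2$ and that its highest weight is a multiple of the short dominant root. We then replace this factor by $SO(7)$. This changes neither $V$ nor $Kv$, because $G_2$ is transitive on orthonormal $2$-frames in $\R^7$.

\subsection{An invariant of the highest weight}
In this subsection $V$ may be any self-dual irreducible module. Its invariant form $B$ is symmetric or skew, and is scaled so that $|B(v_-,v)|=1$ for a unit lowest weight vector $v_-$.

Let $k$ be the least integer for which $B(x_1\cdots x_kv,v)$, with $x_i\in\Lg$, is not identically zero. This expression is symmetric in the $x_i$, and it vanishes if some $x_i$ lies in $\Lq$. Therefore
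\[ Q(x)=B(x^kv,v)/k! \]
is the term of lowest order in $B(e^xv,v)$, and it depends only on $x$ modulo $\Lq$. Moreover:
\begin{itemize}
\item $Q$ is invariant under $\exp\Ln_+$, and $|Q|$ is invariant under the group $L=\{g\in K:gv\in\C v\}$;
\item under outer tensor products and Cartan products, $k$ adds and $Q$ multiplies;
\item if $B$ is symmetric, then $k$ is even.
\end{itemize}

Scale the form on each simple factor so that long roots have squared length $2$. Choose a Chevalley basis $e_\alpha,f_\alpha$ with $f_\alpha=e_\alpha^*$. Put $n_\alpha=(\lambda,\alpha^\vee)$, so that $|f_\alpha v|^2=n_\alpha$ for $\alpha>0$.

Suppose $\Lg$ is simple, with highest root $\theta$. Grade $\Lg=\sum_{|i|\le2}\Lg_i$ by the eigenvalues of $\theta^\vee$. Let $\Lg'$ be the semisimple subalgebra whose roots are those orthogonal to $\theta$. Let $k'$ and $Q'$ be the data of the $\Lg'$-module $V'$ generated by $v$. Write
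\[ f=\sum_{\alpha>0}c_\alpha f_\alpha=c_\theta f_\theta+f_1+f_0,\qquad f_i\in\Lg_{-i}. \]
For a positive root $\beta$ of $\Lg'$, let $C_\beta$ be the coefficient of $f_\beta$ in $\frac12[[e_\theta,f_1],f_1]$, and put $C=\sum C_\beta f_\beta$. Note that $C_\beta$ is a linear combination of the products $c_\alpha c_{\alpha'}$ with $\alpha+\alpha'=\theta+\beta$ and $(\alpha,\theta)=(\alpha',\theta)=1$.

\begin{lem}\label{rec}
We have $k=n_\theta+k'$. If $c_\theta\ne0$, then $|Q(f)|=|c_\theta|^{n_\theta}|Q'(f_0+C/c_\theta)|$.
\end{lem}

\begin{proof}
The element $Y=[e_\theta,f_1]/c_\theta$ lies in $\Lg_1\subset\Ln_+$ and satisfies $[Y,c_\theta f_\theta]=-f_1$. Hence
\[ \Ad_{\exp Y}f\equiv c_\theta f_\theta+f_0+C/c_\theta\pmod\Lq . \]
In particular $Q$ does not vanish identically on $\C f_\theta+\Lg'$. Under $\mathfrak{sl}_2(\theta)\times\Lg'$, the vector $v$ generates $S^{n_\theta}\C^2\otimes V'$, and this module contains $v_-$. So for $x\in\Lg'$ we have $B(e^{cf_\theta+x}v,v)=c^{n_\theta}B'(e^xv,v)$, up to a constant of modulus one. Compare the terms of lowest order.
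\end{proof}

Taking the highest roots of the simple factors, passing to $\Lg'$ and iterating produces Kostant's cascade of orthogonal roots~\cite{Ko}. The product of the corresponding reflections is the longest element of the Weyl group. Let $\beta_1,\beta_2,\ldots$ be the cascade roots not orthogonal to $\lambda$, and write $n_i=n_{\beta_i}$ and $d_i=d_{\beta_i}$. Self-duality and Lemma~\ref{rec} give
\begin{equation}\label{casc}
2\lambda=\sum n_i\beta_i,\qquad k=\sum n_i .
\end{equation}
So $k$ is the invariant of Dadok used in~\cite{GT,GS}.

\subsection{The case $k=2$}
By~\eqref{casc}, $\lambda$ is a highest root or half the sum of two cascade roots. This leaves the following representations (compare~\cite{GT}):
\begin{itemize}
\item those transitive on the sphere, for which there is nothing to prove;
\item the adjoint representations;
\item $Sp(m)$ on traceless quaternionic Hermitian matrices, and $F_4$ on traceless octonionic Hermitian $3\times3$ matrices;
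\item $Sp(l)\times Sp(m)$ on quaternionic $l\times m$ matrices.
\end{itemize}
The last three items are isotropy representations of symmetric spaces. In them $p$ is conjugate, respectively, to a multiple of $i\theta$, of $\mathrm{diag}(1,-1,0,\ldots)$, and of a matrix unit. In each case $p$ lies on the line of a restricted root in a Cartan subspace.

A normal geodesic from $p$ can be moved into that subspace by the isotropy group of $p$. There, the distance to $M$ equals the distance to the Weyl orbit of $p$. Distinct roots of equal length form an angle of at least $\pi/3$, so $r(M)\ge\pi/6$.

\subsection{The case $k\ge4$}
We first verify condition (ii).

\begin{prop}\label{neck}
If $k\ge4$ and $q\in M\setminus\{p\}$ is orthogonal to $T_pM$, then $\ip pq\le\frac12$.
\end{prop}

\begin{proof}
For this proof, rescale the form so that $|\lambda|=1$. We may assume that $\varphi=\ip pq$ lies in $(0,1)$. Write $q=j(z)$ with $z\in Kv$, and put $a=\ip zv$ and $b=\ip{\sigma z}v$. Since $T_pM=j(i\R v+T)$, the hypothesis says that
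\[ a+b=\varphi,\qquad(\sigma z)^T=-z^T . \]

Let $F=\sum F_\alpha\in\Ln_-$, with $F_\alpha\in\Lg_{-\alpha}$, satisfy $Fv=Dz^T$. By~\eqref{mv}, $m(z,v)=aH+F$ and $m(\sigma z,v)=bH-F$. The invariance of $B$ gives $m(z,\sigma v)=-m(v,\sigma z)=-\bar bH+F^*$. With $m=m(z)$, relation~\eqref{mz} therefore reads
\begin{equation}\label{two}
aH+F\in am+\Ln_z,\qquad-\bar bH+F^*\in\bar bm+\Ln_z .
\end{equation}
The sum of the two left sides is self-adjoint, because $a+b$ is real. Pairing it with $m$ shows that $a+\bar b$ is real, so $a$ and $b$ are real. A self-adjoint element of $\Ln_z$ is zero, hence
\begin{equation}\label{phim}
\varphi m=(a-b)H+F+F^* .
\end{equation}

Put $c=(m,H)=\ip{Hz}z$. Then~\eqref{phim} gives
\[ a-b=\varphi c,\qquad1-c^2=2|F|^2/\varphi^2 . \]
Also $F\ne0$. Otherwise $c=\pm1$, so $z$ would be a multiple of $v$ or $\sigma v$, and $\varphi=\pm1$.

From~\eqref{two} we get $Fz=a(1-H)z$ and $F^*z=b(1+H)z$. Hence
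\[ \ip{[F,H]z}z=\ip{Hz}{F^*z}-\ip{Fz}{Hz}=\varphi\,(|Hz|^2-c^2). \]
By~\eqref{phim}, the left side equals $(m,[F,H])=\sum d_\alpha|F_\alpha|^2/\varphi$. We conclude that
\[ \ip{(1-H^2)z}z=\Sigma/\varphi^2,\qquad\text{where }\Sigma=\sum(2-d_\alpha)|F_\alpha|^2 . \]
Here $\Sigma>0$, since $d_\alpha\le2$, and equality would force $k=1$.

Now consider $y=z-\sigma z$. As $k>2$, we have $B((1-H^2)z,z)=0$, so
\[ \ip{(1-H^2)y}y=2\Sigma/\varphi^2 . \]
The operator $1-H^2$ is nonnegative. It preserves the orthogonal subspaces $T$ and $\sigma T$, in which $y$ has components $2z^T$ and $-2\sigma(z^T)$. It acts on $F_\alpha v$ by $d_\alpha(2-d_\alpha)$, and $z^T=\sum F_\alpha v/d_\alpha$. Therefore
\[ 2\Sigma/\varphi^2\ge8\ip{(1-H^2)z^T}{z^T}=8\Sigma , \]
that is, $\varphi\le\frac12$.
\end{proof}

We turn to condition (i). The form $B$ vanishes on $\C v+T$, so $j$ maps this space isometrically onto $\R p+T_pM$. Let $x\in\Lk$, write $(xv)^T=fv$ with $f\in\Ln_-$, and put $w=\sff(fv,fv)$. Then $|fv|\le|xp|$, and
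\[ x^2v\equiv f^2v\equiv w\pmod{\C v+T}. \]
Since $k>3$, we have $B(w,\C v+T)=0$. So $j(w)$ is the component of $x^2p$ normal to $M$ in the sphere, and
\begin{equation}\label{IIreal}
|\sff^M(xp,xp)|^2=|w|^2+\re B(w,w)=|w|^2+\re B(f^4v,v).
\end{equation}
If $k>4$, the last term vanishes, and Proposition~\ref{curv} bounds the principal curvatures by $\sqrt2$. The remaining case is covered by the next result, which is proved in Section~\ref{roots}.

\begin{prop}\label{four}
If $k=4$, $f\in\Ln_-$ and $|fv|=1$, then $|w|^2+24|Q(f)|\le3$. Equivalently, $24|Q(f)|\le1+R(fv)$.
\end{prop}

\section{Reduction to a problem about root systems}\label{roots}

Throughout this section $k=4$. Write $f=\sum_{d_\alpha>0}c_\alpha f_\alpha$ and $p_\alpha=n_\alpha|c_\alpha|^2$, so that $\sum p_\alpha=1$. We compare both $R$ and $Q$ with linear functions of the $p_\alpha$.

\subsection{A lower bound for $R$}
For $d_\alpha>0$ put
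\[ z_\alpha=\sum_i\frac{n_i(\alpha,\beta_i)}{d_\alpha+d_i}=\sum_i(\alpha,\beta_i^\vee)\frac{d_i}{d_\alpha+d_i},\qquad Z=\sum p_\alpha z_\alpha . \]

\begin{lem}\label{lower}
We have $R(fv)\ge Z^2/2$. Moreover $z_{\beta_i}=1$, and $z_\alpha\ge-2$ for all $\alpha$.
\end{lem}

\begin{proof}
For $u=fv$, the component of $\mu(u_t)$ in $i\Lt$ is $\sum p_\alpha e^{-2d_\alpha t}\alpha$. Let $Y(t)=\sum n_ie^{-2d_it}\beta_i$. Then
\[ \int_0^\infty|Y|^2dt=\tfrac12\sum n_i=2,\qquad\int_0^\infty(\mu(u_t),Y)\,dt=\tfrac12Z . \]
The Cauchy--Schwarz inequality gives the first claim, and the second is immediate.

For the third, Bessel's inequality gives $\sum_i|(\alpha,\beta_i^\vee)|\le4$, while $\sum_i(\alpha,\beta_i^\vee)d_i=2d_\alpha>0$. If the negative coefficients $(\alpha,\beta_i^\vee)$ add up to at least $-2$, we are done. Otherwise they add up to $-3$, and there is a single positive coefficient, equal to $1$. Its $d_i$ exceeds that of each negative term, so it compensates for one of the three negative units.
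\end{proof}

It therefore suffices to find numbers $s_\alpha$ such that
\begin{equation}\label{goal}
4|Q(f)|^{1/2}\le\sum s_\alpha p_\alpha\qquad\text{and}\qquad3s_\alpha\le2+z_\alpha\ \text{ for all }\alpha .
\end{equation}
Indeed, \eqref{goal} and the convexity of the square yield
\[ 24|Q(f)|\le\frac32\Bigl(\frac{2+Z}3\Bigr)^2\le1+\frac{Z^2}2\le1+R(fv). \]

\subsection{A normal form}
In proving Proposition~\ref{four} we may restrict $f$ to a dense set and conjugate it by $L$.

\begin{lem}\label{normal}
Let $\Lg$ be simple with $1\le k\le4$, and not $G_2$ on $\C^7$. Every $f$ in a dense subset of $\Ln_-$ has an $L$-conjugate with the following properties.
\begin{enumerate}
\item[(a)] $c_\alpha=0$ whenever $(\alpha,\theta)=1$ and $d_\alpha=d_\theta$.
\item[(b)] $|Q(f)|=|c_\theta|^{n_\theta}\prod_{\beta_i\ne\theta}|c_{\beta_i}+C_{\beta_i}/c_\theta|^{n_i}$.
\end{enumerate}
If $n_\theta=1$ or $n_\theta=k$, then (b) reduces to $|Q(f)|=\prod_i|c_{\beta_i}|^{n_i}$.
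\end{lem}

\begin{proof}
We may assume $c_\theta\ne0$. Choose a conjugate that maximizes $|c_\theta|$. For $\alpha$ as in (a), $\theta-\alpha$ is a root of $L$. Differentiating along its root vectors gives $c_\alpha=0$.

Let $L'$ be the analogue of $L$ for $\Lg'$. Conjugation by $L'$ preserves $c_\theta$ and property (a), and $f_0+C/c_\theta$ transforms equivariantly modulo $\Lq$. We are also free to perturb $f_0$. So (b) follows from Lemma~\ref{rec} by induction, once we know that the last assertion applies to each simple factor of $\Lg'$ that acts nontrivially on $V'$.

No such factor is $G_2$. Let $\beta$ be the highest root of one of them. If $n_\theta=1$, then either $\beta$ is long and $n_\beta=1$, or the factor is of type $A_1$. If $n_\theta\ge2$, then $k'\le2$. In all cases $n_\beta$ equals $1$ or the invariant $k$ of that factor, as required.

It remains to prove the last assertion, which is clear if $n_\theta=k$. If $n_\theta=1$, then $\Lg\ne G_2$, so all $d_\alpha$ lie in $\frac12\mathbb Z$. By (a), only roots with $d_\alpha\le\frac12$ occur in $f_1$. A relation $\alpha+\alpha'=\theta+\beta$ between two of them forces $d_\beta\le0$. Hence every $C_{\beta_i}$ vanishes.
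\end{proof}

\subsection{The estimate}
Apply Lemma~\ref{normal} to each simple factor. If $|Q(f)|=\prod|c_{\beta_i}|^{n_i}$, the inequality of the means gives $4|Q|^{1/2}\le\sum p_{\beta_i}$. Then~\eqref{goal} holds with $s_{\beta_i}=1$ and all other $s_\alpha=0$.

Otherwise, exactly one simple factor has $n_\theta\in\{2,3\}$ and $k'>0$. Let $I$ index the roots $\beta_i\ne\theta$ of this factor, and let $J$ index those of the other factors. Then $n_\theta\ge k'$, and
\[ |Q|=|c_\theta|^{n_\theta-k'}\prod_{i\in I}|c_\theta c_{\beta_i}+C_{\beta_i}|^{n_i}\prod_{i\in J}|c_{\beta_i}|^{n_i}. \]
The inequality of the means, together with $2|c_\theta c_{\beta_i}|\le|c_\theta|^2+|c_{\beta_i}|^2$, gives
\begin{equation}\label{amgm}
4|Q|^{1/2}\le\sum_ip_{\beta_i}+2\sum_{i\in I}n_i|C_{\beta_i}| .
\end{equation}
We keep $s_{\beta_i}=1$, and $s_\alpha=0$ unless stated otherwise.

\emph{Suppose $n_\theta=3$.} Then $\lambda=\frac12(3\theta+\beta)$ for a single root $\beta$ with $n_\beta=1$. For $(\alpha,\theta)=1$, put $e=(\alpha,\beta)\in[-1,1]$, so that $d_\alpha=\frac12(3+e)$. The weight $\nu=\lambda-\theta$ satisfies $(\nu,\alpha)=\frac12(1+e)\ge0$, and it agrees with $\lambda$ on $\Lg'$. Hence it is dominant. It is self-dual with $k=2$.

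For the module of highest weight $\nu$, Lemma~\ref{rec} reads $|Q_\nu(f)|=|c_\theta c_\beta+C_\beta|$. Setting $c_\theta=0$, we find
\[ 2|C_\beta|=|B(f_1v_\nu,f_1v_\nu)|\le|f_1v_\nu|^2=\sum_{(\alpha,\theta)=1}\frac{(\nu,\alpha)}{d_\alpha}\,p_\alpha\le\frac12\sum_{(\alpha,\theta)=1}p_\alpha . \]
So we take $s_\alpha=\frac12$ for these roots. Now $z_\alpha=3/(d_\alpha+3)+e/(d_\alpha+d_\beta)$. This is positive if $e\ge0$, and it exceeds $\frac23-1$ if $e<0$. Thus~\eqref{goal} holds.

\emph{Suppose $n_\theta=2$.} The factor is not $G_2$, by the convention made in Section~\ref{real}. Let $c_\alpha c_{\alpha'}\ne0$ occur in $C_\beta$, where $\beta=\beta_i$ with $i\in I$. By Lemma~\ref{normal}(a), $d_\alpha,d_{\alpha'}\le\frac32$. On the other hand, $d_\alpha+d_{\alpha'}=2+d_\beta\ge\frac52$. Roots with $d_\alpha=\frac32$ are short.

If $\beta$ is long, then $n_\beta=d_\beta=1$ and $d_\alpha=d_{\alpha'}=\frac32$. Since $|\alpha+\alpha'|^2=4$, we get $\alpha=\alpha'=\frac12(\theta+\beta)$. The structure constants of $B_2$ give $|C_\beta|=|c_\alpha|^2=p_\alpha/3$. Different $\beta$ give different $\alpha$, so we take $s_\alpha=\frac23$ for these roots. As $z_\alpha>0$, \eqref{goal} holds.

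If $\beta$ is short, the factor is $B_m$ with $m\ge3$ odd, since no other cascade outside $G_2$ contains a short root. In the usual coordinates $\theta=\varepsilon_1+\varepsilon_2$. One of $\alpha,\alpha'$ is $\varepsilon_1$ or $\varepsilon_2$ and has product $\frac32$ with $\lambda$. This forces $\lambda=(\frac32,\frac12,\ldots,\frac12)$, with $k=3+\frac12(m-1)$. Hence $m=3$, and only one representation is left.

\subsection{The group $Spin(7)$ on $\R^{48}$}
Here $v=e\otimes\psi\in\C^7\otimes\C^8$. Under $Spin(5)$, write $\C^7=\C e\oplus\C^5\oplus\C e'$ and $\C^8=\C^4\oplus\C^4$, with $\psi$ in the first copy.

A vector $a\in\C^5$ acts on $\C^4$ by Clifford multiplication, with $a^2=B(a,a)$ and $a^*=\bar a$. The quaternionic structure $J$ of $\C^4$ satisfies $Ja=\bar aJ$. The map $b\mapsto b\psi$ sends $\C^5$ onto $(J\psi)^\perp$, with nonzero singular values $1,\sqrt2,\sqrt2$, as one sees on weight vectors.

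An element of $\Ln_-$ has the form $f=f_a+g$, where $g\in\mathfrak{so}(5,\C)$ satisfies $g\psi\perp\psi$ and $g^2\psi=0$, and where
\[ f_ae=a,\qquad f_ab=-B(a,b)e',\qquad f_a(\xi,\xi')=(0,a\xi/\sqrt2). \]
Put $\eta=g\psi$, $N_1=|a|^2$ and $N_2=|f\psi|^2=|\eta|^2+\frac12|a\psi|^2$. Then $N_1+N_2=1$. For every $b\in\C^5$,
\[ (f^2+f_{b-ga})v=\bigl(b-B(a,a)e'\bigr)\otimes\psi+2a\otimes f\psi+e\otimes\bigl(0,(2a\eta+b\psi)/\sqrt2\bigr). \]
The three terms are orthogonal, and $w$ is the normal component of their sum.

Write $a\eta=\gamma J\psi+\chi$ with $\chi\perp J\psi$, and put $\rho_1=|B(a,a)|$ and $\rho_2=\sqrt2|\gamma|$. Then
\[ 24|Q(f)|=6|B(f^2e,e)B(f^2\psi,\psi)|=6\rho_1\rho_2 . \]
Choosing $b$ with $b\psi=-\frac23\chi$ and $|b|\le\frac23|\chi|$, we obtain
\begin{equation}\label{w48}
|w|^2\le\rho_1^2+\rho_2^2+4N_1N_2+\tfrac43|\chi|^2 .
\end{equation}

To bound $|\chi|$, multiply $a$ and $\eta$ by unit scalars so that $B(a,a)\ge0$ and $\gamma\ge0$. With $\epsilon=\eta-\bar aJ\psi/\sqrt2$ we then have
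\[ |a-\bar a|^2=2(N_1-\rho_1),\qquad|\epsilon|^2=N_2-\rho_2 . \]
Moreover $a\eta\equiv(a-\bar a)\eta+\bar a\epsilon$ modulo $\C J\psi$. Setting $\Delta=1-\rho_1-\rho_2$, the Cauchy--Schwarz inequality gives
\[ |\chi|\le|a-\bar a|\,|\eta|+\sqrt2\,|a|\,|\epsilon|\le\sqrt{2\Delta}. \]
Since $\rho_1^2+\rho_2^2+6\rho_1\rho_2\le2(\rho_1+\rho_2)^2$, it follows from~\eqref{w48} that
\[ |w|^2+24|Q(f)|\le2(1-\Delta)^2+1+\tfrac83\Delta=3-\tfrac43\Delta+2\Delta^2 . \]
This is at most $3$ if $\Delta\le\frac23$. If $\Delta>\frac23$, then $24|Q(f)|<\frac16$, while $|w|^2\le2$ by Proposition~\ref{curv}. This completes the proof of Proposition~\ref{four}, and with it that of Theorem~\ref{A}(b).

\section{The case of disconnected groups}\label{disc}

Put $E=\R^{n+1}$. Call a subgroup of $O(E)$ \emph{scalar} if it spans a division algebra. We use three known facts.
\begin{itemize}
\item If $K$ is reducible, then $\diam(S^n/K)\ge\pi/2$.
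\item If $\diam(S^n/K)<\pi/4$, then every normal subgroup of $K$ is irreducible or scalar \cite[\S3]{GLLM}.
\item The connected groups transitive on spheres are $SO(m)$, $U(m)$, $SU(m)$, $Sp(m)$, $Sp(m)U(1)$, $Sp(m)Sp(1)$, $G_2$, $Spin(7)$ and $Spin(9)$.
\end{itemize}

\begin{prop}\label{norm}
If $K\subset O(E)$ normalizes a closed, connected, irreducible and nontransitive subgroup $G$, then $\diam(S^n/K)\ge\pi/6$.
\end{prop}

\begin{proof}
If $G$ is of quaternionic type, replace it by $G\cdot Sp(1)$. This group is of real type, is normalized by $K$, and is not transitive, by the list above. In the complex case, $K$ preserves the complex structure up to sign.

The orbit $Gv$ consists of the unit vectors whose line is stable under some Borel subalgebra. Hence the orbit $M\ne S^n$ of Theorem~\ref{A} is $K$-invariant, and $\diam(S^n/K)\ge r(M)\ge\pi/6$.
\end{proof}

\begin{prop}\label{finite}
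If $n\ge4$, $K$ is closed and $K^0$ is scalar, then $\diam(S^n/K)>\delta_0$.
\end{prop}

\begin{proof}
Suppose not, and note that $\delta_0<\pi/8$. Among the division algebras spanned by scalar groups that contain $K^0$ and are normalized by $K$, choose a maximal one $\F$. Let $Z$ be its group of elements of norm one. Replacing $K$ by $KZ$, we may assume $Z\subset K$. Then $K/Z$ is finite.

We will use the following observation twice.
\begin{quote}
$(*)$ If a normal subgroup $G$ of $K$ commutes with $Z$ and $ZG$ is irreducible, then $G$ is irreducible with commutant $\F$.
\end{quote}
Indeed, if $G$ were scalar, then $E$ would be a simple module over a tensor product of two division algebras, forcing $\dim E\le4$. So $G$ is irreducible. Its commutant contains $\F$, and equals $\F$ by maximality.

Let $K_1$ be the centralizer of $Z$ in $K$. Then $ZK_1$ has index at most $2$ in $K$. It is larger than $Z$, because $K$ is irreducible and $\dim E\ge5$. Choose a minimal normal subgroup $N/Z$ of $K/Z$ inside $ZK_1/Z$. Then $N=ZN_1$, where $N_1=N\cap K_1$.

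By maximality $N$ is not scalar, so it is irreducible. By $(*)$, $N_1$ spans $\End_\F E$. Let $Z_1$ be the center of $Z$. Then $N_1/Z_1\cong S^l$ for a finite simple group $S$ and some $l\geq1$.

\emph{Case 1: $S$ is abelian.} For $g\in N_1/Z_1$ and $y\in S^n$, let $t_g(y)\in[0,1]$ be the squared length of the projection of $gy$ to $\F y$. Then $\Phi=\sum_gt_g^2$ is a $K$-invariant polynomial of degree $8$. By Lemma~\ref{bern}, it suffices to show that $\Phi$ is not constant.

The sum of the orthogonal projections onto the lines $g\F y$ is symmetric and commutes with $N_1$, so it is a multiple of the identity. Taking traces gives
\[ \sum_gt_g\equiv|S|^l/\dim_\F E . \]
This constant exceeds $1$, because $N_1$ spans $\End_\F E$.

We claim that at some point $y$ all $t_g(y)$ lie in $\{0,1\}$. If $\F=\C$, let $A$ be a maximal abelian subgroup of $N_1$. Otherwise $Z_1=\{\pm1\}$ and $N_1$ is not abelian, so $|S|=2$ and every element squares to $\pm1$. In that case let $A$ be maximal among the subgroups of exponent $2$.

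Let $E_0$ be a joint eigenspace of $A$. Elements of $N_1$ that do not centralize $A$ map $E_0$ into $E_0^\perp$. Hence the elements that centralize $A$ span $\End_\F E_0$. Each of them lies in $A$ or is skew-symmetric. So $E_0$ is a single line $\F y$, which proves the claim.

At this point $\Phi$ attains its upper bound $\sum t_g$. If $\Phi$ were constant, every $t_g$ would take only the values $0$ and $1$, and so would be constant. But $t_g\equiv1$ only for the trivial class, contradicting $\sum t_g>1$.

\emph{Case 2: $S$ is not abelian and $l\ge2$.} The group $G=[N_1,N_1]$ is a central product of quasisimple groups $G_1,\ldots,G_l$, permuted transitively by $K$, and $N=ZG$. Let $\hat G_i$ be the identity component of the group of orthogonal elements in the algebra spanned by $G_i$. That group has abelian component group, so $G_i\subset\hat G_i$.

The connected group $Z^0\hat G_1\cdots\hat G_l$ is therefore irreducible, and it is normalized by $K$. It has two distinct isomorphic simple factors. As $n\ne3$, it is not transitive. This contradicts Proposition~\ref{norm}.

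\emph{Case 3: $S$ is not abelian and $l=1$.} Now $G=[N_1,N_1]$ is quasisimple. By $(*)$ it is irreducible with commutant $\F$, so $K/Z$ embeds in $\Aut G\subset\Aut S$. By Lemma~\ref{table} in the Appendix, $K$ preserves a nonempty finite union of $\F$-lines whose closed $\delta_0$-neighborhood does not cover $S^n$. Hence $\diam(S^n/K)>\delta_0$, a contradiction.
\end{proof}

\section{Conclusion}

Theorem~\ref{A}(a) was proved in Section~\ref{complex}. Part (b) was proved in Section~\ref{real} for $k=2$, and for $k\ge4$ it follows from Proposition~\ref{neck}, formula~\eqref{IIreal} and Proposition~\ref{four}.

For the last assertion of Theorem~\ref{A}, note that principal curvatures depend only on $K^0$. If $K^0$ acts trivially, there is nothing to prove. Otherwise apply (a) or (b) to a nontrivial irreducible summand of $K^0$, whose unit sphere is totally geodesic in $S^n$.

For Theorem~\ref{B} we may assume $\diam(S^n/K)<\pi/4$. Then $K$ is irreducible, and $K^0$ is irreducible or scalar. If $K^0$ is irreducible, Proposition~\ref{norm} gives the bound $\pi/6$. Otherwise $K$ is disconnected and $\dim K\le3$, which proves (a). In this remaining situation, (b) is Proposition~\ref{finite} when $n\ge4$. For $n=3$ and $n=2$, the bounds $\delta_0$ and $2\delta_0$ are proved in \cite[Theorem~A and \S3]{DGMS}.

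\section{Appendix: Quasisimple groups}

Let $G\subset O(n+1)$, with $n\ge4$, be a finite irreducible quasisimple group. Let $\F$ be its commutant and $S$ its simple quotient. Let $d$ be the degree of the associated complex irreducible character. Thus $d=n+1$ if $\F=\R$, and $d=(n+1)/2$ otherwise.

Put $s=\sin^2\delta_0=0.10267\ldots$. The squared sine of the distance from a random point of $S^n$ to a fixed $\F$-line has a beta distribution with parameters $\frac12(n+1-\dim\F)$ and $\frac12\dim\F$. So the $\delta_0$-neighborhood of a line has relative volume at most $1/\tau$, where
\[ \tau_\R=\frac{\sqrt{\pi(d-1)(1-s)/2}}{s^{(d-1)/2}},\qquad\tau_\C=s^{1-d},\qquad\tau_\HH=\frac{s^{2-d}}{1+(d-2)(1-s)} . \]
The last two expressions are exact. The first uses $\Gamma(a+1)\ge\sqrt a\,\Gamma(a+\frac12)$.

\begin{lem}\label{table}
The normalizer of $G$ preserves a nonempty set of fewer than $\tau$ lines.
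\end{lem}

\begin{proof}
The orbit of any line has at most $|\Aut S|$ elements. If $G$ preserves a set of $\nu$ lines, then its normalizer preserves a set of at most $\nu|\Out S|$ lines. The deleted permutation module of $A_{d+1}$ has $\nu=d+1$, and $4(d+1)<\tau_\R$ for $d\ge5$. We set this module aside.

\emph{Suppose $d>250$.} Then $\tau>3^{d-1}$, and we show that $|\Aut S|<3^{d-1}$. This is clear for the sporadic groups, the Tits group and $A_m$ with $m\le60$. For $A_m$ with $m>60$ it follows from $d\ge m(m-3)/4$ \cite[\S4]{GLLM}.

Now let $S$ be of Lie type. Let $\ell$ be the rank of the algebraic group and $q\ge2$ the usual parameter, where $q^2$ is the field size for the Suzuki and Ree groups. The order formulas give $|\Aut S|\le q^{4\ell^2}$. The bounds of Landazuri and Seitz~\cite{LS} give $q^\ell\le2d+1$; their exceptional groups all have $q^\ell\le81$, so they satisfy this too. Hence
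\[ \log_2|\Aut S|\le4\bigl(\log_2(2d+1)\bigr)^2<(d-1)\log_23 . \]

\emph{Suppose $d\le250$.} Hiss and Malle~\cite{HM} list all faithful irreducible characters of quasisimple groups in this range, together with their indicators. Comparing $|\Aut S|$ with $\tau$ along their list leaves only the cases in Table~1, where the notation is that of~\cite{At}.

\[\begin{array}{|c|c|l|r|l|c|r|}
\hline
\F&d&G&\nu&\text{lines}&|\Out S|&\tau>\\
\hline
\R&6&U_4(2)&36&\text{roots of }E_6&2&785\\
\R&7&U_3(3),\ S_6(2)&63&\text{roots of }E_7&\le2&2600\\
\R&8&2.A_8,\ 2.A_9&120&\text{roots of }E_8&2&9000\\
\R&8&2.S_6(2),\ 2.O_8^+(2)&120&\text{roots of }E_8&\le6&9000\\
\R&13&S_4(5)&156&\text{Siegel parabolic}&2&10^6\\
\R&23&Co_3&276&\text{Leech lattice}&1&10^{11}\\
\R&23&Co_2&2300&\text{Leech lattice}&1&10^{11}\\
\R&24&2.Co_1&98280&\text{Leech lattice}&1&10^{12}\\
\hline
\C&3&L_2(7)&21&\text{reflections}&2&94\\
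\C&3&3.A_6&45&\text{reflections}&4&94\\
\C&4&2.A_7&120&\text{subgroup }7{:}3&2&923\\
\C&4&2.U_4(2)&40&\text{reflections}&2&923\\
\C&5&U_4(2)&45&\text{reflections}&2&8990\\
\C&6&6.L_3(4)&2880&\text{element of order }7&12&87000\\
\C&6&6.U_4(3)&126&\text{reflections}&8&87000\\
\C&12&6.Suz&32760&\text{Leech lattice}&2&10^{10}\\
\hline
\HH&4&2.A_5,\ 2.A_6&6&\text{simplex in }\HH P^1=S^4&\le4&33\\
\HH&6&2.L_2(13)&84&\text{element of order }13&2&1960\\
\HH&6&U_3(3)&864&\text{element of order }7&2&1960\\
\HH&6&2.J_2&315&\text{reflections}&2&1960\\
\HH&10&U_5(2)&165&\text{reflections}&2&10^6\\
\hline
\end{array}\]
\begin{center}\textsc{Table~1}\end{center}

In each row, $G$ preserves a set of at most $\nu$ lines. Where an element or a subgroup is named, it fixes a line, and we take the orbit of that line. For $S_4(5)$ this is the line of the delta function in the Weil representation. The entry ``reflections'' refers to the root lines of the associated complex or quaternionic reflection group~\cite{ST,Co}.

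We have $\nu|\Out S|<\tau$ in every row except that of $3.A_6$. There the $45$ lines are the fixed lines of the involutions of $G$, so the normalizer already preserves them, and $45<\tau$.
\end{proof}

\end{document}
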